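\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}

\title{Fitting in Every Norm, and Equilateral Sets of Polynomial Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A normed space \emph{fits} a list of vectors if some linear map sends all of them to its unit sphere. For Gaussian vectors and the Euclidean norm this is ellipsoid fitting, where Hsieh, Kothari, Potechin and Xu showed that $\Omega(d^2)$ vectors in $\R^d$ can be fitted. We prove fitting theorems that hold for every norm.

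Fitting the edges of a simplex is Petty's problem of finding large equilateral sets. We prove that every normed space of large dimension $N$ contains at least $N^{1/500}$ points at pairwise distance exactly $1$. To our knowledge this is the first polynomial bound. The previous general bound was $\exp(c\sqrt{\log N})$, due to Swanepoel and Villa. We also prove that every $d$-dimensional normed space fits $cd^2/\log^8d$ Gaussian vectors in $\R^d$ with high probability, while none fits more than $d^2$.

Both proofs put the norm in a position where the normals to its unit sphere are isotropic, and then hide the required corrections inside Gaussian noise.
\end{abstract}

\section{Introduction}

Given vectors $v_1,\dots,v_n\in\R^d$ and a normed space $X$, when is there a linear map $T:\R^d\to X$ with $\|Tv_i\|=1$ for every $i$? When there is, we say that $X$ \emph{fits} the vectors.

If $X$ is Euclidean, the conditions read $v_i^\top\Lambda v_i=1$ for the positive semidefinite matrix $\Lambda=T^\top T$. This is ellipsoid fitting. For independent Gaussian vectors, Saunderson, Parrilo and Willsky \cite{SPW13} predicted a threshold at $n=d^2/4$. The bound $d^2/\mathrm{polylog}(d)$ was proved in \cite{PTVW22,KD22}, and the logarithms were removed by Hsieh, Kothari, Potechin and Xu \cite{HKPX23} and in \cite{TW23,BMMP23}. The sharp threshold is now known \cite{MW26,CPTX26,KS26}.

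These results rely on the constraints being linear in $\Lambda$. For a general norm there is no such change of variables, and one faces a system of nonlinear equations that need not be smooth. A classical instance takes the vectors to be the edges $e_i-e_j$ of a simplex. A fit is then an \emph{equilateral set}: a set of points $Te_i$ at pairwise distance $1$.

\begin{question}[Petty \cite{Pet71}]
How large an equilateral set must an $N$-dimensional normed space contain? Are there always $N+1$ points, as in Euclidean space?
\end{question}

Brass \cite{Bra99} and Dekster \cite{Dek00} showed that the answer tends to infinity, and their method gives $c(\log N)^{1/3}$ points. Swanepoel and Villa \cite{SV08} improved this to $\exp(c\sqrt{\log N})$, which is the best general bound we know of. Our main result is a polynomial bound.

\begin{theorem}[Main result]\label{thm:main}
For all sufficiently large $N$, every real normed space of dimension $N$ contains an equilateral set of at least $N^{1/500}$ points.
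\end{theorem}

Our second result shows that the quadratic capacity of ellipsoids is shared by every norm, up to logarithmic factors.

\begin{theorem}[Gaussian vectors in every norm]\label{thm:gauss}
There is an absolute constant $c>0$ with the following property. Let $X$ be a real normed space of dimension $\ell\le d$, and let $v_1,\dots,v_n\sim\mathcal N(0,I_d)$ be independent.
\begin{enumerate}
\item If $n\le c\,\ell d/\log^8d$, then with probability $1-O(d^{-7})$ there is a surjective linear map $T:\R^d\to X$ with $\|Tv_i\|=1$ for all $i$.
\item If $n>\ell d$, then almost surely $X$ does not fit $v_1,\dots,v_n$.
\end{enumerate}
\end{theorem}

Taking $\ell=d$, every origin-symmetric convex body in $\R^d$ has, with high probability, an invertible linear image whose boundary passes through $cd^2/\log^8d$ given Gaussian points.

\begin{remark}
We have not optimized the exponents $1/500$ and $8$. Theorem~\ref{thm:main} falls short of a linear bound. We also do not know whether the logarithms in Theorem~\ref{thm:gauss} can be removed for every norm, as they can for ellipsoids.
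\end{remark}

\begin{table}[ht]
\centering
\begin{tabular}{lll}
\hline
\textbf{Problem} & \textbf{Source} & \textbf{Bound}\\ \hline\hline
Equilateral sets, every norm & \cite{Bra99,Dek00} & $c(\log N)^{1/3}$\\
 & \cite{SV08} & $\exp(c\sqrt{\log N})$\\
 & \textbf{this paper} & $N^{1/500}$\\ \hline
Gaussian vectors, Euclidean norm & \cite{HKPX23,TW23,BMMP23} & $cd^2$\\
 & \cite{MW26,CPTX26,KS26} & $(1-o(1))\,d^2/4$\\ \hline
Gaussian vectors, every norm & \textbf{this paper} & $cd^2/\log^8d$\\ \hline
\end{tabular}
\caption{Number of points that can be guaranteed.}
\end{table}

\subsection{Technical overview}

\paragraph{Equilateral sets.}
Start with $m$ independent Gaussian points. Scale the norm so that all their pairwise differences lie in the unit ball $K$, but only just. By Gaussian isoperimetry, each difference is then within Euclidean distance $O(\sqrt{\log m})$ of the boundary of $K$.

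We give each pair a weight in $[0,1]$ that controls how far its two points are pushed apart. The Poincar\'e--Miranda theorem produces an equilateral set if the following hold, whatever the other weights are:
\begin{enumerate}
\item a pair with weight $1$ has its difference outside the interior of $K$;
\item a pair with weight $0$ has its difference inside $K$.
\end{enumerate}

The natural direction of a push is the normal to $K$ at the boundary point nearest to the difference. A fixed point argument gives a linear position in which this normal is isotropic. This does not suffice, because two pairs that share a point can have correlated normals. In Euclidean space they meet at $60$ degrees. We therefore remove, at each point, the few directions that are predictable from that point alone. The directions removed at two independent points are almost orthogonal, so the two pushes together retain their strength. Convexity then gives the first condition.

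The second condition is the main difficulty. Each point receives about $m$ pushes from other pairs, with weights that may depend on all the randomness. A union bound over the $2^m$ extreme choices is far too weak. Lemma~\ref{lem:hide} avoids it. We hide the adversary's signs among many decoy directions with random signs, and then hide the randomly signed sum in the Gaussian noise of the other endpoint.

\paragraph{Gaussian vectors.}
Here there are almost $d^2$ constraints, and the corrections disturb each other too much to be made all at once. We split the coordinates of $\R^d$ into $O(\log^3d)$ blocks and build $T$ one block at a time. Lemma~\ref{lem:sim} shows that one block can give every point a prescribed drift plus noise that is \emph{exactly} independent and Gaussian, provided the matrix of drifts has small operator norm. The position is chosen to guarantee this. The points then follow independent copies of one controlled random walk, which we steer close to a nearly flat part of the unit sphere. A last block removes the remaining error.

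\subsection{Comparison to prior works}

The use of a fixed point theorem to make distances exactly equal is due to Brass and Dekster \cite{Bra99,Dek00}. They apply it in an almost Euclidean subspace. Swanepoel and Villa \cite{SV08} combine it with the Alon--Milman dichotomy between subspaces close to $\ell_2^k$ and to $\ell_\infty^k$, which is the source of the bound $\exp(c\sqrt{\log N})$. We do not pass to a subspace close to a model space.

Our last correction in Theorem~\ref{thm:gauss} is an analogue of the identity perturbation analyzed in \cite{KD22,HKPX23}, with a sum of $w_i\psi_iv_i^\top$ over normals $\psi_i$ in place of the sum of $w_iv_iv_i^\top$. Fitting Gaussian vectors in non-Euclidean spaces is also the subject of a recent preprint of Aubrun and Stavrakakis \cite{AS26}. We have not been able to compare its statements with Theorem~\ref{thm:gauss}, and we make no claim to the question itself.

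Several ingredients adapt known ideas. Paouris, Tikhomirov and Valettas \cite{PTV22} use a topological argument to balance the partial derivatives of a norm. Our drift is a discretization of F\"ollmer's \cite{Fol85}. Building a solution by stochastic control follows work on the perceptron \cite{ES22}, and Lemma~\ref{lem:sim} is in the spirit of Bolthausen's conditioning argument \cite{Bol14}. Locating flat boundary points by inner tangent balls is familiar from \cite{SW90}.

\section{Proof of main result}\label{sec:main}

Write $X=(\R^N,\|\cdot\|)$. We use $|\cdot|$ for the Euclidean norm, $\gamma$ for the standard Gaussian measure, and $g$ for a standard Gaussian vector. Logarithms are natural. The standard facts we need are collected in Section~\ref{sec:prelim}.

This section defines a candidate family of configurations and shows that one of them is equilateral. The proofs of Lemmas~\ref{lem:position} and~\ref{lem:hide} are deferred to Section~\ref{sec:machinery}.

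\subsection{Candidate construction}

For a nonzero positive semidefinite matrix $A$, put $K_A=\{x:\|Ax\|\le1\}$. We work with the signed Euclidean distance to the boundary of $K_A$, in the form
\[
f_A(x)=\max\left\{\frac{\ip{A\xi,x}-1}{|A\xi|}\ :\ \|\xi\|_{X^*}=1,\ A\xi\ne0\right\}.
\]
The following properties are checked in Appendix~\ref{app}.

\begin{proposition}\label{prop:dist}
The function $f_A$ is convex, even, $1$-Lipschitz and invariant under translations by $\ker A$. It has the same sign as $\|Ax\|-1$. It is differentiable almost everywhere, and $|\nabla f_A|=1$ wherever it is differentiable. The map $(A,x)\mapsto f_A(x)$ is continuous.
\end{proposition}

\begin{lemma}[Isotropic normals]\label{lem:position}
For every $\alpha\in(0,1)$ there is an $A$ such that
\[
\gamma(K_A^c)=\alpha\qquad\text{and}\qquad \E\big[\nabla f_A(g)\nabla f_A(g)^\top\big]=\frac1NI .
\]
\end{lemma}

Set
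\[
m=\lceil N^{1/500}\rceil,\qquad \alpha=m^{-3},\qquad \tau=m^{-216},\qquad R=5\sqrt{\log m}.
\]
Fix $A$ as in Lemma~\ref{lem:position}, and write $K=K_A$ and $f=f_A$. Let $g_1,\dots,g_m$ be independent standard Gaussian vectors. For $i\ne j$ put
\[
x_{ij}=\frac{g_i-g_j}{\sqrt2},\qquad \varphi_{ij}=\nabla f(x_{ij}).
\]
Each $x_{ij}$ is standard Gaussian, and $\varphi_{ji}=-\varphi_{ij}$. The matrix
\[
B_i=\E\big[\varphi_{ij}\varphi_{ij}^\top\mid g_i\big]
\]
does not depend on the choice of $j$. Let $P_i$ be the orthogonal projection onto the span of the eigenvectors of $B_i$ with eigenvalue greater than $\tau$. It is a function of $g_i$ alone.

\begin{definition}[Candidate configuration]
Let $\delta_{ij}=(I-P_i)\varphi_{ij}$. For weights $w_{ij}=w_{ji}\in[0,1]$, define
\[
p_i(w)=\frac{g_i}{\sqrt2}+R\sum_{j\ne i}w_{ij}\delta_{ij}.
\]
\end{definition}

Since $\delta_{ij}-\delta_{ji}=(2I-P_i-P_j)\varphi_{ij}$, we have
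\begin{equation}\label{eq:diff}
p_i(w)-p_j(w)=x_{ij}+Rw_{ij}(2I-P_i-P_j)\varphi_{ij}
+R\sum_{k\ne i,j}\big(w_{ik}\delta_{ik}-w_{jk}\delta_{jk}\big).
\end{equation}
Conditionally on $g_i$, the vectors $\delta_{ik}$ with $k\ne i,j$ are independent, identically distributed and independent of $g_j$. They satisfy
\begin{equation}\label{eq:spread}
|\delta_{ik}|\le1,\qquad \E\big[\delta_{ik}\delta_{ik}^\top\mid g_i\big]=(I-P_i)B_i(I-P_i)\preceq\tau I .
\end{equation}

\subsection{Controlling the side effects}

The next lemma says that pushes in independent, well-spread directions rarely move a Gaussian point out of a convex set. This remains true when their weights are chosen after everything else has been seen.

\begin{lemma}[Hiding adversarial pushes]\label{lem:hide}
Let $C\subseteq\R^N$ be closed and convex. Let $\delta_1,\dots,\delta_h$ be independent copies of a random vector $\delta$ with $|\delta|\le1$ and $\E\,\delta\delta^\top\preceq\tau I$, and let $g$ be independent of them. For every $S>0$ and every integer $L\ge h$,
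\[
\Pr\Big[\exists\,w\in[-1,1]^h:\ g+S\sum_{k=1}^hw_k\delta_k\notin C\Big]
\le4\gamma(C^c)+2hL\sqrt\tau\,e^{S^2/2}+\frac hL .
\]
\end{lemma}

\begin{lemma}\label{lem:good}
For large $N$, with positive probability the following hold for all ordered pairs $i\ne j$:
\begin{enumerate}
\item $f(x_{ij})\ge-4.9\sqrt{\log m}$;
\item $\|P_iP_j\|_\op\le1/100$;
\item $\sum_{k\ne i,j}|\ip{\varphi_{ij},\delta_{ik}}|\le1/200$;
\item $x_{ij}+2R\sum_{k\ne i,j}w_k\delta_{ik}\in K$ for all choices of $w_k\in[-1,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $i\neq j$. We bound the probability that each statement fails.

(1) The set $K^c$ has measure $\alpha$. By Fact~\ref{fact:iso}, its neighborhood of radius $2\sqrt{2\log(1/\alpha)}=\sqrt{24\log m}$ has measure at least $1-\alpha$. Since $f$ is $1$-Lipschitz and positive on $K^c$, the failure probability is at most $m^{-3}$.

(2) We have $\tau P_i\preceq B_i$ and $\E B_i=I/N$, so $\E P_i\preceq I/(\tau N)$. By independence,
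\[
\E\|P_iP_j\|_\op^2\le\E\tr(P_iP_j)=\tr\big((\E P_i)^2\big)\le\frac1{\tau^2N}.
\]
By Markov's inequality the failure probability is at most $10^4m^{432}/N\le m^{-3}$.

(3) Condition on $g_i$ and $g_j$. Then $\varphi_{ij}$ is a fixed unit vector, and \eqref{eq:spread} bounds the expectation of each summand by $\sqrt\tau$. The failure probability is at most $200m\sqrt\tau\le m^{-3}$.

(4) Condition on $g_i$. Apply Lemma~\ref{lem:hide} with
\[
g=-g_j,\quad C=\{y:(g_i+y)/\sqrt2\in K\},\quad h=m-2,\quad L=m^4,\quad S=2\sqrt2\,R .
\]
Here $e^{S^2/2}=m^{100}$, and the average of $\gamma(C^c)$ over $g_i$ is $\alpha$. The failure probability is therefore at most
\[
4m^{-3}+2m^5\cdot m^{-108}\cdot m^{100}+m^{-3}=7m^{-3}.
\]

Summing over the pairs, the total failure probability is at most $10/m<1$.
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
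Fix an outcome as in Lemma~\ref{lem:good}. For $i<j$, define the continuous function $h_{ij}(w)=f(p_i(w)-p_j(w))$ on $[0,1]^{\binom m2}$.

Suppose that $w_{ij}=0$. By \eqref{eq:diff}, $p_i(w)-p_j(w)$ is the midpoint of
\[
x_{ij}+2R\sum_{k\ne i,j}w_{ik}\delta_{ik}\qquad\text{and}\qquad
-\Big(x_{ji}+2R\sum_{k\ne i,j}w_{jk}\delta_{jk}\Big).
\]
Both lie in $K$, by item (4) and the symmetry of $K$. Hence $h_{ij}(w)\le0$.

Suppose that $w_{ij}=1$. Item (2) gives
\[
\|P_i+P_j\|_\op=\left\|\begin{pmatrix}P_i&P_iP_j\\P_jP_i&P_j\end{pmatrix}\right\|_\op\le1.01,
\]
so $\ip{\varphi_{ij},(2I-P_i-P_j)\varphi_{ij}}\ge0.99$. By convexity, $f(x_{ij}+y)\ge f(x_{ij})+\ip{\varphi_{ij},y}$ for every $y$. Apply this to \eqref{eq:diff}, using item (1) and item (3) for both $(i,j)$ and $(j,i)$. We obtain
\[
h_{ij}(w)\ge-4.9\sqrt{\log m}+0.99R-0.01R=0 .
\]

By the Poincar\'e--Miranda theorem, all the $h_{ij}$ vanish at some $w$. This means that $\|Ap_i(w)-Ap_j(w)\|=1$ for all $i\ne j$.
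\end{proof}

\section{Machinery for arbitrary norms}\label{sec:machinery}

\subsection{Preliminaries}\label{sec:prelim}

We use Brouwer's fixed point theorem and its Poincar\'e--Miranda form. The latter says that a continuous map $h:[0,1]^n\to\R^n$ has a zero if, for each $i$, $h_i\le0$ on the face $w_i=0$ and $h_i\ge0$ on the face $w_i=1$. We also use the following results.

\begin{fact}[Gaussian isoperimetry \cite{Bor75}]\label{fact:iso}
Let $\Phi$ be the standard normal distribution function. The closed $t$-neighborhood of a Borel set $E$ has Gaussian measure at least $\Phi(\Phi^{-1}(\gamma(E))+t)$.
\end{fact}

\begin{fact}[{\cite[Theorem 24.5]{Roc70}}]\label{fact:grad}
Suppose that convex functions $f_j:\R^N\to\R$ converge pointwise to $f$, that $x_j\to x$, and that $f$ is differentiable at $x$. Then any subgradients of $f_j$ at $x_j$ converge to $\nabla f(x)$.
\end{fact}

\begin{fact}[Hypercontractivity; see \cite{OD14}]\label{fact:hyper}
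Let $F=\sum_jF_j$ be the decomposition of $F\in L^2(\gamma)$ by Hermite degree. For $0\le\rho\le1$ and $p\ge2$,
\[
\sum_j\rho^{2j}\|F_j\|_2^2\le\|F\|_{1+\rho^2}^2,\qquad \|F_j\|_p\le p^{j/2}\|F_j\|_2 .
\]
\end{fact}

\begin{fact}[Gaussian matrices \cite{DS01}]\label{fact:sing}
Let $Y$ be an $N\times k$ standard Gaussian matrix with $N\le k$. Each of the bounds $s_{\min}(Y)\ge\sqrt k-\sqrt N-t$ and $\|Y\|_\op\le\sqrt k+\sqrt N+t$ fails with probability at most $e^{-t^2/2}$.
\end{fact}

\begin{fact}[Matrix Chernoff bounds \cite{Tro12}]\label{fact:chernoff}
Let $Y$ be a sum of independent positive semidefinite $D\times D$ matrices, each of operator norm at most $b$. If $\E Y\preceq\mu I$ and $s\ge e\mu$, then $\Pr[\lambda_{\max}(Y)\ge s]\le D(e\mu/s)^{s/b}$. If $\E Y\succeq\mu I$ and $0\le t\le1$, then $\Pr[\lambda_{\min}(Y)\le(1-t)\mu]\le De^{-t^2\mu/(2b)}$.
\end{fact}

\subsection{Choosing the position}

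Let $\mathcal S$ be the set of positive semidefinite $N\times N$ matrices of trace $1$. We state the fixed point argument in a form that serves both theorems.

\begin{lemma}[Balancing]\label{lem:balance}
Let $\mathcal C$ be a continuous map from $\mathcal S$ to the nonzero positive semidefinite matrices. Suppose that $\ker\Sigma\subseteq\ker\mathcal C(\Sigma)$ for all $\Sigma$. Then there is an invertible $\Sigma\in\mathcal S$ for which $\mathcal C(\Sigma)$ is a multiple of the identity.
\end{lemma}

\begin{proof}
Map $\Sigma$ to the point of $\mathcal S$ nearest to $\Sigma-\mathcal C(\Sigma)$ in Frobenius norm. By Brouwer's theorem this map has a fixed point $\Sigma$. It satisfies $\ip{\mathcal C(\Sigma),\Sigma'-\Sigma}\ge0$ for all $\Sigma'\in\mathcal S$. Thus $\ip{\mathcal C(\Sigma),\Sigma}=\lambda_{\min}(\mathcal C(\Sigma))$, and the range of $\Sigma$ lies in the bottom eigenspace of $\mathcal C(\Sigma)$.

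If $\Sigma$ were singular, the bottom eigenvalue would be $0$. Then $\mathcal C(\Sigma)$ would vanish on both the range and the kernel of $\Sigma$, which is impossible. So $\Sigma$ is invertible, and the bottom eigenspace is all of $\R^N$.
\end{proof}

For $\Sigma\in\mathcal S$, write $\|\Sigma g\|=|g|\cdot\|\Sigma(g/|g|)\|$. The two factors are independent and almost surely positive, and $|g|$ has a positive density on $(0,\infty)$. So $\|\Sigma g\|$ has a continuous distribution function that is strictly increasing on $(0,\infty)$. Consequently there is a unique positive multiple $A_\alpha(\Sigma)$ of $\Sigma$ with $\gamma(K_{A_\alpha(\Sigma)}^c)=\alpha$, and it depends continuously on $\Sigma$.

\begin{proof}[Proof of Lemma~\ref{lem:position}]
With $A=A_\alpha(\Sigma)$, set $\mathcal C(\Sigma)=\E[\nabla f_A(g)\nabla f_A(g)^\top]$. By Proposition~\ref{prop:dist}, this matrix has trace $1$ and vanishes on $\ker\Sigma$. It is continuous in $\Sigma$ by Fact~\ref{fact:grad} and dominated convergence. Now apply Lemma~\ref{lem:balance}.
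\end{proof}

\subsection{Hiding adversarial pushes}

\begin{proof}[Proof of Lemma~\ref{lem:hide}]
Let $\pi$ be the probability to be bounded. As $C$ is convex, it suffices to consider $w\in\{\pm1\}^h$.

Take independent copies $\delta_{k,l}$ of $\delta$ for $k\in[h]$ and $l\in[L]$. For an array of signs $\epsilon=(\epsilon_{k,l})$, put
\[
Y=g+S\sum_{k,l}\epsilon_{k,l}\delta_{k,l}.
\]
Let $\pi_0=\Pr[Y\notin C]$ when the signs are uniform and independent of everything else. We first compare $\pi_0$ with $\gamma(C^c)$, and then $\pi$ with $\pi_0$.

\paragraph{Random signs hide in the Gaussian.}
Let $Z=\pm S\delta$ with a uniform sign, and let $Z'=\pm S\delta'$ be an independent copy. The density of $g+Z$ with respect to $\gamma$ is $x\mapsto\E_Z\,e^{\ip{Z,x}-|Z|^2/2}$. Its variance under $\gamma$ is
\[
\E\,e^{\ip{Z,Z'}}-1=\E\cosh\big(S^2\ip{\delta,\delta'}\big)-1\le e^{S^2}\,\E\ip{\delta,\delta'}^2\le e^{S^2}\tau .
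\]
So the total variation distance between $g+Z$ and $g$ is at most $\frac12\sqrt\tau e^{S^2/2}$. Adding the same independent vector to both does not increase this distance. Adding the $hL$ terms one at a time therefore gives
\begin{equation}\label{eq:null}
\pi_0\le\gamma(C^c)+\tfrac12hL\sqrt\tau\,e^{S^2/2}.
\end{equation}

\paragraph{Adversarial signs hide among random signs.}
Call $\mathbf l=(l_1,\dots,l_h)\in[L]^h$ \emph{bad} if $g+S\sum_kw_k\delta_{k,l_k}\notin C$ for some $w\in\{\pm1\}^h$. Let $w(\mathbf l)$ be the lexicographically first such $w$, or the all-ones vector if $\mathbf l$ is not bad. It depends on $g$ and on the $\delta_{k,l}$.

Define a second law for the signs. Choose $\mathbf l$ uniformly, set $\epsilon_{k,l_k}=w_k(\mathbf l)$ for every $k$, and choose all other signs uniformly. Let $\pi_1=\Pr[Y\notin C]$ under this law.

The tuple $\mathbf l$ is bad with probability $\pi$. When it is bad, $Y$ is a point outside $C$ plus a vector that is symmetric given $g$, the $\delta_{k,l}$ and $\mathbf l$. If $y\notin C$, then at least one of $y\pm z$ lies outside $C$. Hence $\pi_1\ge\pi/2$.

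Given $g$ and the $\delta_{k,l}$, the second law of the signs has density
\[
\rho(\epsilon)=\E_{\mathbf l}\prod_{k=1}^h\big(1+w_k(\mathbf l)\,\epsilon_{k,l_k}\big)
\]
with respect to the uniform law. For independent uniform $\mathbf l$ and $\mathbf l'$,
\[
\E_\epsilon\,\rho^2=\E_{\mathbf l,\mathbf l'}\prod_{k=1}^h\big(1+w_k(\mathbf l)w_k(\mathbf l')\mathbf 1[l_k=l_k']\big)
\le\Big(1+\frac1L\Big)^h\le1+\frac{2h}L .
\]
This bound holds however $w(\mathbf l)$ depends on $g$ and on the directions. By Cauchy--Schwarz,
\[
\pi_1\le\pi_0+\sqrt{\pi_0\cdot2h/L}\le2\pi_0+\frac h{2L}.
\]
Thus $\pi\le4\pi_0+h/L$, and \eqref{eq:null} completes the proof.
\end{proof}

\section{Fitting Gaussian vectors}\label{sec:gauss}

We now prove Theorem~\ref{thm:gauss}. We may assume that $d$ is large. The parameters in this section are
\begin{gather*}
\theta=\frac{10^{-3}}{\sqrt{\log d}},\qquad L=20\log d,\qquad \eta=\frac{\theta^2}{e^2L},\qquad q=\Big\lceil\frac{20\log d}{\eta}\Big\rceil,\\
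k=\Big\lfloor\frac d{2q}\Big\rfloor,\qquad N=\min\{\ell,\lfloor k/100\rfloor\},\qquad \eps=d^{-8},\qquad r=d^{-5}.
\end{gather*}
We will use $q$ blocks of $k$ coordinates each. Note that $q=\Theta(\log^3d)$ and $300\,\theta^4q\le\log d$.

Identify an $N$-dimensional subspace $X_0\subseteq X$ with $\R^N$. For $\Sigma\in\mathcal S$, let $A=A_{1/2}(\Sigma)$, $K=K_A$ and $f=f_A$. Lemmas~\ref{lem:target}--\ref{lem:walk} hold for every $\Sigma$, and we choose $\Sigma$ afterwards.

\subsection{The target: nearly flat boundary points}

Define
\[
\omega(x)=\max_{|y|\le r}\big[f(x+y)+f(x-y)-2f(x)\big],\qquad
\chi(x)=\max\Big\{0,\ 1-\frac{|f(x)|+\omega(x)}{4\eps}\Big\}.
\]
If $f$ is differentiable at $x$, then convexity gives
\begin{equation}\label{eq:flat}
0\le f(x+y)-f(x)-\ip{\nabla f(x),y}\le\omega(x)\qquad\text{for }|y|\le r .
\end{equation}

\begin{lemma}\label{lem:target}
We have $f(0)\le-1/2$ and $\E\,\chi(g)\ge d^{-9}$.
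\end{lemma}

\begin{proof}
Every symmetric slab containing $K$ has Gaussian measure at least $1/2$, and hence half-width at least $1/2$. This gives $f(0)\le-1/2$. By convexity, $f\le-t$ on $(1-2t)K$ for $0\le t\le 1/2$.

Put $\rho=d^{-2}$. Since $\gamma(sK)\ge s^N\gamma(K)$ for $0\le s\le1$, the set $\{f\le-\rho-\eps\}$ has measure in $[0.49,0.5]$. By Fact~\ref{fact:iso}, the measure of $\{f\le-\rho\}$ is larger by at least $\eps/3$. So the set
\[
H=\{x:\ |x|\le d,\ -\rho-\eps<f(x)\le-\rho,\ f\text{ is differentiable at }x\}
\]
satisfies $\gamma(H)\ge\eps/4$.

For $x\in H$, put $\varphi=\nabla f(x)$ and $J(x)=x+\rho\varphi$. Convexity and the Lipschitz bound give $f(J(x))=f(x)+\rho\in[-\eps,0]$. They also give
\[
f(J(x)+y)\le f(x)+|\rho\varphi+y|\le f(J(x))+\ip{\varphi,y}+\frac{|y|^2}{2\rho}.
\]
Hence $\omega(J(x))\le r^2/\rho=\eps$, and $\chi\ge1/2$ on $J(H)$.

The gradient of a convex function is monotone, so $|J(x)-J(x')|\ge|x-x'|$. Thus $J$ does not decrease Lebesgue measure. The Gaussian densities at $x$ and $J(x)$ differ by a factor of at most $2$. It follows that $\gamma(J(H))\ge\eps/8$ and $\E\,\chi(g)\ge\eps/16\ge d^{-9}$.
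\end{proof}

\subsection{Steering one point}

Put $s_t=(1-\eta)^{t/2}$ and $\sigma_t=\sqrt\eta\,s_t$, so that $s_t^2=\sigma_t^2+s_{t+1}^2$ and $s_q\le d^{-10}$. Define
\[
u_t(x)=\E\,\chi(x+s_tg)>0,\qquad a_t(x)=\sigma_t\nabla\log u_t(x),\qquad
\delta_t(x)=\frac{a_t(x)}{\max\{1,|a_t(x)|/\theta\}} .
\]

\begin{definition}[The controlled walk]
Let $z_0,\dots,z_{q-1}$ be independent standard Gaussian vectors in $\R^N$. Set $x_0=0$ and $x_{t+1}=x_t+\sigma_t\big(z_t+\delta_t(x_t)\big)$.
\end{definition}

The following estimate is proved in Appendix~\ref{app}.

\begin{lemma}[One step]\label{lem:step}
Suppose that $u_t(x)\ge e^{-L}$. Then $\delta_t(x)=a_t(x)$, and the ratio $Q=u_{t+1}\big(x+\sigma_t(g+a_t(x))\big)/u_t(x)$ satisfies
\[
\Pr[Q<1/2]\le2d^{-12},\qquad \E\big[Q^{-1}\mathbf 1[Q\ge1/2]\big]\le1+300\,\theta^4 .
\]
\end{lemma}

\begin{lemma}\label{lem:walk}
With probability at least $1-d^{-9}$, we have $|f(x_q)|+\omega(x_q)\le5\eps$.
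\end{lemma}

\begin{proof}
Let $\mathcal E_t$ be the event that $u_s(x_s)\ge e^{-L}$ and $u_{s+1}(x_{s+1})\ge u_s(x_s)/2$ for all $s<t$. Lemmas~\ref{lem:target} and~\ref{lem:step} give, by induction on $t\le q$,
\[
\E\big[\mathbf 1_{\mathcal E_t}/u_t(x_t)\big]\le d^9(1+300\,\theta^4)^t\le d^{10}.
\]
So the probability that $\mathcal E_t$ holds and $u_t(x_t)<e^{-L}=d^{-20}$ is at most $d^{-10}$. Considering the first time that either condition fails, we get
\[
\Pr[u_q(x_q)<d^{-20}]\le(q+1)d^{-10}+2qd^{-12}\le d^{-9}.
\]
Since $\Pr[|g|>d]<d^{-20}$, the bound $u_q(x_q)\ge d^{-20}$ forces $\chi>0$ at some point within distance $ds_q\le d^{-9}$ of $x_q$. The function $|f|+\omega$ is $5$-Lipschitz, which proves the claim.
\end{proof}

We now choose the position. Let
\[
\mathcal C(\Sigma)=\E\Big[\sum_{t<q}\delta_t(x_t)\delta_t(x_t)^\top+\nabla f(x_q)\nabla f(x_q)^\top\Big].
\]
The vector $x_q$ has a density, so the last term is well defined and has trace $1$. The functions $f$, $\chi$ and $u_t$ are invariant under translations by $\ker\Sigma$, so $\mathcal C(\Sigma)$ vanishes on $\ker\Sigma$.

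The functions $\chi$, $u_t$ and $\nabla u_t(x)=\E[g\,\chi(x+s_tg)]/s_t$ are jointly continuous in $(\Sigma,x)$. Hence, for fixed noise, the walk is continuous in $\Sigma$. Fact~\ref{fact:grad} and dominated convergence show that $\mathcal C$ is continuous.

By Lemma~\ref{lem:balance}, we may fix an invertible $\Sigma$ with
\begin{equation}\label{eq:kappa}
\mathcal C(\Sigma)=\kappa I,\qquad \kappa\le\frac{q\theta^2+1}N=O\Big(\frac{\log^2d}N\Big).
\end{equation}

\subsection{Steering all points with one matrix}

\begin{lemma}[Exact simulation of a drift]\label{lem:sim}
Let $n\ge N$ and $k\ge100N$. Let $V$ be an $n\times k$ standard Gaussian matrix, and let $D$ be a fixed $n\times N$ matrix. From $V$, $D$ and independent auxiliary randomness one can construct a $k\times N$ matrix $O$ with $O^\top O=I$ and an $n\times N$ standard Gaussian matrix $Z$ with the following property. If $\|D\|_\op\le\sqrt k/4$, then
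\[
VO=D+Z
\]
with probability at least $1-2e^{-k/50}$.
\end{lemma}

\begin{proof}
Let $U$ be an $n\times N$ matrix with orthonormal columns whose span contains the columns of $D$. Put $Y=U^\top V$ and $B=U^\top D+Z'$, where $Z'$ is an independent $N\times N$ standard Gaussian matrix.

If $\|B\|_\op<s_{\min}(Y)$, choose a $k\times N$ matrix $O'$ with orthonormal columns in $\ker Y$, depending only on $Y$. Set
\[
O=Y^\top(YY^\top)^{-1}B+O'\big(I-B^\top(YY^\top)^{-1}B\big)^{1/2}.
\]
Then $O^\top O=I$ and $YO=B$. Otherwise, let $O$ be any fixed matrix with orthonormal columns. In both cases put
\[
Z=UZ'+(I-UU^\top)VO .
\]

The matrix $O$ is a function of $(Y,Z')$, and $(I-UU^\top)V$ is independent of $(Y,Z')$. So, given $(Y,Z')$, the second summand of $Z$ is distributed as $I-UU^\top$ times an $n\times N$ standard Gaussian matrix. Hence $Z$ is standard Gaussian. In the first case, $VO=UB+(I-UU^\top)VO=D+Z$.

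Finally, apply Fact~\ref{fact:sing} with $t=\sqrt k/5$. Except with probability $2e^{-k/50}$, we have $s_{\min}(Y)\ge0.7\sqrt k$ and $\|Z'\|_\op\le0.4\sqrt k$. If $\|D\|_\op\le\sqrt k/4$, we are then in the first case.
\end{proof}

\subsection{Wrapping up}

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
We have $N=\Omega(\ell/\log^3d)$. It therefore suffices to prove part (1) for $n=\lfloor c'dN/\log^5d\rfloor$, with $c'$ a small absolute constant. Then $N\le n\le d^2$, and \eqref{eq:kappa} gives $n\kappa\le k/100$.

\paragraph{Approximate fit.}
Split the matrix with rows $v_i$ into blocks $V_0,\dots,V_{q-1}$ of $k$ columns each, and a final block with $d'\ge d/2$ columns. Write $v_i'$ for the rows of the final block.

We construct $n$ walks $x^{(i)}$. At time $t$, let $D_t$ have rows $\delta_t(x_t^{(i)})$. Apply Lemma~\ref{lem:sim} to $V_t$ and $D_t$, conditionally on the past, to obtain $O_t$ and $Z_t$. Use row $i$ of $Z_t$ as the noise for walk $i$. Given the past, $Z_t$ is standard Gaussian. So the walks are independent copies of the controlled walk, and they are independent of the final block.

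Write $y_i=x_q^{(i)}$ and $\psi_i=\nabla f(y_i)$, and let $\Psi$ have rows $\psi_i$. Each of $D_0,\dots,D_{q-1},\Psi$ has independent rows of length at most $1$, with second moment at most $\kappa I$. By Fact~\ref{fact:chernoff}, except with probability $(q+1)N(16e/100)^{k/16}$, all these matrices have squared operator norm at most $k/16$.

By Lemmas~\ref{lem:walk} and~\ref{lem:sim}, with probability $1-O(d^{-7})$ we also have $V_tO_t=D_t+Z_t$ for all $t$, and
\begin{equation}\label{eq:close}
|f(y_i)|+\omega(y_i)\le5\eps\qquad\text{for all }i .
\end{equation}
On this event $y_i=T_0v_i$, where $T_0=[\sigma_0O_0^\top,\dots,\sigma_{q-1}O_{q-1}^\top,0]$.

\paragraph{The linearized system.}
Define the $n\times n$ matrix $G$ by $G_{ij}=\ip{\psi_i,\psi_j}\ip{v_i',v_j'}/d'$. Then
\[
d'G=\sum_{a=1}^{d'}E_a\Psi\Psi^\top E_a,
\]
where $E_a$ is the diagonal matrix formed from column $a$ of the final block.

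Except with probability $O(d^{-9})$, every entry of that block has absolute value at most $5\sqrt{\log d}$. Replace larger entries by $0$, and condition on $\Psi$. The summands are then independent and positive semidefinite, with norm at most $2k\log d$. Since $|\psi_i|=1$, each has expectation at least $0.9I$. Moreover $d'/k\ge q=\Omega(\log^3d)$. By Fact~\ref{fact:chernoff}, with probability $1-O(d^{-9})$,
\begin{equation}\label{eq:gram}
G\succeq\tfrac12I,\qquad |\ip{v_i',v_j'}|\le25\,d'\log d\quad\text{for all }i,j .
\end{equation}

\paragraph{Exact fit.}
For $w\in\R^n$ with $|w|\le12d\eps$, define $T_w:\R^d\to\R^N$ by
\[
T_wv=T_0v+\frac1{d'}\sum_jw_j\ip{v_j',v'}\,\psi_j ,
\]
where $v'$ denotes the last $d'$ coordinates of $v$. We have $\ip{\psi_i,T_wv_i-y_i}=(Gw)_i$. By \eqref{eq:gram},
\[
|T_wv_i-y_i|\le25\log d\cdot\sqrt n\,|w|\le r .
\]
Let $h_i(w)=f(T_wv_i)$. Then \eqref{eq:flat} and \eqref{eq:close} give $|h_i(w)-(Gw)_i|\le5\eps$.

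It follows that the continuous map $w\mapsto G^{-1}(Gw-h(w))$ sends the ball $|w|\le12d\eps$ to itself. This remains true if $5\eps$ is replaced by $6\eps$. By Brouwer's theorem the map has a fixed point, at which $h(w)=0$. That is, $\|AT_wv_i\|=1$ for all $i$.

\paragraph{Surjectivity.}
Write $X=X_0\oplus X_1$. The matrix $T_0$ has rank $N$, so there is a linear map $T_1:\R^d\to X_1$ that is onto and vanishes on the row space of $T_0$. On that row space $T_w$ agrees with $T_0$, and $A$ is invertible. Hence $T_w'=AT_w+\beta T_1$ is onto $X$ for every $w$ and every $\beta>0$.

On the ball we have $|f(T_wv_i)|\le5\eps+r<-f(0)$, so $T_wv_i\ne0$. Repeat the preceding argument with
\[
h_i(w)=f\Big(\frac{\|T_w'v_i\|}{\|AT_wv_i\|}\,T_wv_i\Big).
\]
For small $\beta$, this changes $h_i$ by at most $\eps$, uniformly on the ball. The new $h_i$ vanishes exactly when $\|T_w'v_i\|=1$. This proves part (1).

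\paragraph{The upper bound.}
Condition on the directions $\hat v_i=v_i/|v_i|$. A fit requires $(|v_i|)_{i\le n}$ to lie in the image of the map $T\mapsto(1/\|T\hat v_i\|)_{i\le n}$. This map is locally Lipschitz on an open subset of $\R^{\ell d}$. If $n>\ell d$, its image has Lebesgue measure zero in $\R^n$. The lengths $|v_i|$ have a joint density and are independent of the directions, so part (2) follows.
\end{proof}

\begin{thebibliography}{BMMP23}
\small
\bibitem[AS26]{AS26} G.~Aubrun and E.~Stavrakakis. Fitting Gaussian vectors in normed spaces. arXiv:2610.20299, 2026.
\bibitem[BMMP23]{BMMP23} A.~S. Bandeira, A.~Maillard, S.~Mendelson and E.~Paquette. Fitting an ellipsoid to a quadratic number of random points. Preprint, 2023.
\bibitem[Bol14]{Bol14} E.~Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model. \emph{Comm. Math. Phys.} 325, 2014.
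\bibitem[Bor75]{Bor75} C.~Borell. The Brunn--Minkowski inequality in Gauss space. \emph{Invent. Math.} 30, 1975.
\bibitem[Bra99]{Bra99} P.~Brass. On equilateral simplices in normed spaces. \emph{Beitr\"age Algebra Geom.} 40, 1999.
\bibitem[CPTX26]{CPTX26} S.~de la Cerda, A.~Potechin, M.~Tulsiani and J.~Xu. Sharp phase transition for ellipsoid fitting. arXiv:2608.12415, 2026.
\bibitem[Dek00]{Dek00} B.~V. Dekster. Simplexes with prescribed edge lengths in Minkowski and Banach spaces. \emph{Acta Math. Hungar.} 86, 2000.
\bibitem[DS01]{DS01} K.~R. Davidson and S.~J. Szarek. Local operator theory, random matrices and Banach spaces. In \emph{Handbook of the Geometry of Banach Spaces}, vol.~I, 2001.
\bibitem[ES22]{ES22} A.~El Alaoui and M.~Sellke. Algorithmic pure states for the negative spherical perceptron. \emph{J. Stat. Phys.} 189, 2022.
\bibitem[F\"ol85]{Fol85} H.~F\"ollmer. An entropy approach to the time reversal of diffusion processes. In \emph{Stochastic Differential Systems}, Springer, 1985.
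\bibitem[HKPX23]{HKPX23} J.-T. Hsieh, P.~K. Kothari, A.~Potechin and J.~Xu. Ellipsoid fitting up to a constant. arXiv:2307.05954, 2023.
\bibitem[KD22]{KD22} D.~M. Kane and I.~Diakonikolas. A nearly tight bound for fitting an ellipsoid to Gaussian random points. Preprint, 2022.
\bibitem[KS26]{KS26} F.~Koehler and Y.~Sohn. Universality and sharp thresholds for ellipsoid fitting. arXiv:2608.27372, 2026.
\bibitem[MW26]{MW26} T.~Misiakiewicz and G.~G. Wen. The sharp SAT/UNSAT phase transition in random ellipsoid fitting. arXiv:2608.10184, 2026.
\bibitem[O'D14]{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem[Pet71]{Pet71} C.~M. Petty. Equilateral sets in Minkowski spaces. \emph{Proc. Amer. Math. Soc.} 29, 1971.
\bibitem[PTV22]{PTV22} G.~Paouris, K.~Tikhomirov and P.~Valettas. Hypercontractivity and lower deviation estimates in normed spaces. \emph{Ann. Probab.} 50, 2022.
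\bibitem[PTVW22]{PTVW22} A.~Potechin, P.~Turner, P.~Venkat and A.~S. Wein. Near-optimal fitting of ellipsoids to random points. Preprint, 2022.
\bibitem[Roc70]{Roc70} R.~T. Rockafellar. \emph{Convex Analysis}. Princeton University Press, 1970.
\bibitem[SPW13]{SPW13} J.~Saunderson, P.~A. Parrilo and A.~S. Willsky. Diagonal and low-rank decompositions and fitting ellipsoids to random points. In \emph{IEEE Conference on Decision and Control}, 2013.
\bibitem[SV08]{SV08} K.~J. Swanepoel and R.~Villa. A lower bound for the equilateral number of normed spaces. \emph{Proc. Amer. Math. Soc.} 136, 2008.
\bibitem[SW90]{SW90} C.~Sch\"utt and E.~Werner. The convex floating body. \emph{Math. Scand.} 66, 1990.
\bibitem[Tro12]{Tro12} J.~A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12, 2012.
\bibitem[TW23]{TW23} M.~Tulsiani and J.~Wu. Ellipsoid fitting up to constant via empirical covariance estimation. Preprint, 2023.
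\end{thebibliography}

\appendix
\section{Deferred calculations}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop:dist}]
The term indexed by $\xi$ is affine in $x$, and its gradient $A\xi/|A\xi|$ is a unit vector orthogonal to $\ker A$. The term is at most $|x|-1/|A\xi|$. So, locally uniformly in $(A,x)$, only those $\xi$ with $|A\xi|$ bounded away from $0$ can matter. Hence the maximum is attained and is jointly continuous.

Convexity, the Lipschitz bound and translation invariance follow, and convexity gives differentiability almost everywhere. Replacing $\xi$ by $-\xi$ shows that $f_A$ is even. The claim about signs follows from $\|Ax\|=\max_\xi\ip{A\xi,x}$. At a point of differentiability, $\nabla f_A$ equals the gradient of any maximizing term, which is a unit vector.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Write $u=u_t(x)$ and $a=a_t(x)$, and define
\[
F(y)=\frac{\chi(x+s_ty)}u,\qquad W(z)=\frac{u_{t+1}(x+\sigma_tz)}u,\qquad M(z)=e^{\ip{a,z}-|a|^2/2}.
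\]
Then $Q=W(g+a)$, and $M$ is the density of $g+a$ with respect to $\gamma$. All expectations and $L^p$ norms below are taken under $\gamma$.

We have $0\le F\le e^L$ and $\E F=1$, so $\|F\|_{1+1/L}\le e$. Fact~\ref{fact:hyper} gives $\|F_j\|_2\le eL^{j/2}$. Since $W(z)=\E F(\sqrt\eta\,z+\sqrt{1-\eta}\,g)$, we have $W_j=\eta^{j/2}F_j$. Thus $W_0=1$, and
\[
\|W_j\|_2\le e(\eta L)^{j/2}\le\theta^j\qquad(j\ge1).
\]
Gaussian integration by parts gives $W_1(z)=\ip{a,z}$. In particular $|a|\le\theta$, so $\delta_t(x)=a$.

Also $M_0=1$, $M_1=W_1$ and $\|M_j\|_2=|a|^j/\sqrt{j!}\le\theta^j$. By Fact~\ref{fact:hyper}, for $p\ge2$ with $\sqrt p\,\theta\le1/2$,
\begin{equation}\label{eq:lp}
\|W-1\|_p\le2\sqrt p\,\theta,\qquad \|M-W\|_p\le4p\,\theta^2 .
\end{equation}
Let $\mathcal B=\{W<1/2\}$. Taking $p=24\log d$ gives $\gamma(\mathcal B)\le(4\sqrt p\,\theta)^p\le d^{-24}$. Therefore
\[
\Pr[Q<1/2]=\E[M\mathbf 1_{\mathcal B}]\le\|M\|_2\,d^{-12}\le2d^{-12}.
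\]

For the second bound, use the identity
\[
\frac MW=1+(M-W)(2-W)+\frac{(M-W)(1-W)^2}W .
\]
The function $M-W$ has no Hermite components of degree $0$ or $1$, so
\[
\big|\E[(M-W)(2-W)]\big|=\Big|\sum_{j\ge2}\ip{M_j-W_j,W_j}\Big|\le4\theta^4 .
\]
By H\"older's inequality and \eqref{eq:lp}, restricting this expectation to $\mathcal B^c$ changes it by at most $2d^{-12}\le\theta^4$. On $\mathcal B^c$, the last term of the identity contributes at most
\[
2\|M-W\|_2\,\|1-W\|_4^2\le256\,\theta^4 .
\]
Hence $\E[Q^{-1}\mathbf 1[Q\ge1/2]]=\E[(M/W)\mathbf 1_{\mathcal B^c}]\le1+300\,\theta^4$.
\end{proof}

\end{document}
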